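\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{restated}{Theorem~\ref{thm_main} (restated)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\con}{\textsf{connectivity}}
\newcommand{\cT}{\mathcal{T}}

\title{An $\tilde\Omega(n^{1/4})$ Quantum Distributed Sketching Lower Bound\\ for Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study distributed graph sketching with quantum messages and no shared randomness.
Every vertex of an $n$-node graph is a player who knows its own neighbors and sends a single quantum state to a referee.
The referee measures all the states jointly, and has to tell whether the graph is connected.
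With shared randomness, $O(\log^3 n)$ classical bits per player are enough~\cite{AGM12}, and for several other graph problems, quantum fingerprints are known to be a substitute for shared randomness~\cite{LNNO24}.

We prove that for \con{} there is no such substitute: any scheme with error probability at most $1/3$ must use messages of $\Omega((n/\log n)^{1/4})$ qubits.
The bound covers classical schemes with private coins, for which the best previous lower bound was $\Omega(\log^3 n)$~\cite{Yu21}.
It also implies that $\Theta(\log n)$ shared random bits are necessary and sufficient for messages of polylogarithmic length, whether they are classical or quantum.
\end{abstract}

\section{Introduction}
A distributed sketching scheme has one player for each vertex of a graph $G$ on the label set $[n]$.
Player $v$ is given the set $N_G(v)$ of its neighbors and sends one message to a \emph{referee}, who sees nothing else.
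In \con{}, the referee has to output whether $G$ is connected.
This paper considers \emph{quantum} schemes in which the players share neither randomness nor entanglement.
Such a scheme specifies a mixed state $\rho_v(N)$ on $b$ qubits for every vertex $v$ and every set $N\subseteq[n]\setminus\{v\}$, and a measurement that the referee applies to
\[
	\bigotimes_{v\in[n]}\rho_v(N_G(v)).
\]
We call $b$ the \emph{sketch size}.
No limit is placed on computation.
A classical scheme with private coins is the special case where all states are diagonal.

Shared randomness is central to what is known about this problem.
With it, the sketch of Ahn, Guha and McGregor~\cite{AGM12} uses $O(\log^3 n)$ bits, which is optimal~\cite{NY19,Yu21}.
All players in that scheme evaluate the same random hash functions, so that an edge cancels when the sketches of its two endpoints are added.
Without shared randomness, the best upper bound we know of is $O(\sqrt n\log n)$ bits, due to Holm, King, Thorup, Zamir and Zwick~\cite{HKT19}.
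Whether removing the shared randomness permits a stronger lower bound at constant error has remained open, even for classical messages (see~\cite{HL26}).

Quantum messages give some reason to hope for a much better scheme.
A player who does not know which hash function the others use can evaluate all of them in superposition.
For two-party equality, this reduces the message length from $\Theta(\sqrt n)$~\cite{NS96,BK97} to $O(\log n)$~\cite{BCWW01}.
Le Gall, Nadler, Nishimura and Oshman~\cite{LNNO24} showed that the idea extends to many players, and obtained polylogarithmic quantum sketches for a number of graph problems.
We show that no quantum scheme achieves this for \con{}.

\begin{theorem}\label{thm_main}
Every quantum sketching scheme without shared randomness or entanglement that decides \con{} with probability at least $2/3$ on every $n$-node graph has sketch size $\Omega((n/\log n)^{1/4})$.
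\end{theorem}

The same bound holds for the average of the players' sketch sizes, and when each player is entangled with the referee (Section~\ref{sec_ext}).
The theorem rules out sketches of size $n^{o(1)}$, but it does not determine the optimal exponent.
We leave open the gap between $1/4$ and the exponent $1/2$ of~\cite{HKT19}.

\subsection{Related work}

\paragraph{Classical sketching.}
The model was introduced by Becker et al.~\cite{BMN11}, who proved deterministic lower bounds for diameter and subgraph detection by a method that does not extend to \con{}.
Becker, Montealegre, Rapaport and Todinca~\cite{BMRT14} separated determinism, private coins and public coins using other graph problems.
For public coins, Nelson and Yu~\cite{NY19} proved an $\Omega(\log^3 n)$ lower bound for finding a spanning forest, and Yu~\cite{Yu21} proved the same bound for \con{}.
Recently, Robinson and Tan~\cite{RT26} obtained polynomial lower bounds for schemes with tiny error, including $\Omega(n^{1/3})$ for deterministic \con{}, and Holm and Lolck~\cite{HL26} improved on the naive deterministic sketch.
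For deterministic schemes, the bound of~\cite{RT26} is stronger than ours.
To our knowledge, no earlier published bound for \con{} is superpolylogarithmic at constant error, for private coins or for quantum messages.

\paragraph{Quantum simultaneous messages.}
Yao~\cite{Yao03} showed that a two-party public-coin protocol of constant cost can be simulated with $O(\log n)$ qubits and no public coins.
Such simulations are not possible in general.
Gavinsky, Kempe, Regev and de Wolf~\cite{GKRW06} proved this for a two-party relation, and Gavinsky, Ito and Wang~\cite{GIW13} for a promise problem with three or more players.
Montealegre, Rapaport and Valenzuela~\cite{MRV26} gave further multiparty separations.
In graph sketching there is an additional difficulty: every input bit is known to two players, and either of them can report it.

\subsection{What private coins can do}\label{sec_attacks}
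We informally describe three strategies that need no shared randomness.
Our hard instance is shaped by them.
Suppose a set of vertices is attached to the rest of the graph by a few edges, all incident to one vertex $v$, and the referee wants to know where these edges lead.

First, either endpoint of an edge can \emph{sample} it.
With $b$ samples per player, this is likely to reveal one of the edges unless they make up less than a $1/b$ fraction of the edges at their endpoints.

Second, $v$ can hash its neighborhood with a \emph{private} seed and send the seed along.
If the referee knows all the other edges at $v$, it can subtract them.
Hence, those other edges have to be random and partly unknown to the referee.

Third, all players can use one \emph{fixed} linear map of dimension about $b/\log n$.
The edges inside the set cancel as in~\cite{AGM12}, and the referee learns the image of the outgoing edges.
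This identifies them when there are far fewer than $b/\log n$ of them.

Our instance therefore gives $v$ about $b$ outgoing edges, hidden among about $b^2$ random ones.
The outgoing edges are chosen depending on the scheme.
This is unavoidable, because on any fixed distribution one can fix the random bits of the sketch of~\cite{AGM12}.

\subsection{Organization}
Section~\ref{sec_overview} outlines the argument.
Section~\ref{sec_conf} proves the main technical lemma, which finds two neighborhoods of a vertex that produce almost the same messages.
Section~\ref{sec_lb} assembles many such pairs into a hard instance and proves Theorem~\ref{thm_main}.

\section{Overview}\label{sec_overview}

\subsection{The public-coin lower bounds}
We borrow the outer layer of our instance from~\cite{NY19,Yu21}.
In~\cite{Yu21}, there are two small sets of vertices, which we call the \emph{sides} $P_0$ and $P_1$, and many \emph{centers}, each attached to one side.
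An additional edge selects one center, and the answer depends on the side of that center.
The vertices of the sides see which centers are attached to them.
However, as in~\cite{NY19}, there are so few of these vertices that their messages say almost nothing about a typical center.

In those proofs, the other neighbors of a center are leaves, which the referee can identify.
What remains is a one-way communication problem between the center and the referee.
In such a problem private coins are essentially as good as public ones, so this instance cannot give more than a polylogarithmic bound.

\subsection{Our reduction}
We replace the leaves by a random graph on $O(b^2)$ vertices, called the \emph{body} of the center.
A \emph{gadget} consists of a body, a set $K$ of leaves, and two disjoint nonempty sets $X_0$ and $X_1$.
The center is adjacent to $K$ and to one of $X_0$ and $X_1$.
We require that the joint state of all messages sent from the body is almost the same in the two cases.

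Suppose that we have many disjoint gadgets, all with $X_0\subseteq P_0$ and $X_1\subseteq P_1$, where the sides have $O(b\log b)$ vertices.
Then the sides send $O(b^2\log b)$ qubits in total.
If the number of gadgets is a large constant times this, then the side of a typical gadget stays hidden from the referee.
The whole graph has $O(b^4\log b)$ vertices, which gives the theorem.

\subsection{Finding one gadget}
In the classical deterministic setting, one can find two neighborhoods with the same message by the pigeonhole principle.
Here this fails, since $b$ qubits can hold doubly exponentially many states with small pairwise overlaps.
Even a classical hash with a private seed tells any two fixed neighborhoods apart.
Our main technical lemma says that the pigeonhole principle becomes valid again once the center is placed in a body.

\begin{lemma}[main technical lemma, informal]
Fix any scheme with sketch size $b$.
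Choose at random the labels of a body and a set $H$ of $\Theta(b)$ further labels.
With probability at least $1/2$, there are distinct sets $T,T'\subseteq H$ of equal size such that the body sends almost the same state whether its center is joined to $T$ or to $T'$.
\end{lemma}

To prove it, we imagine that the center is attached to $w=\Theta(b)$ independent \emph{groups}, through random edge sets $T_1,\ldots,T_w$.
The body consists of groups $2,\ldots,w$, and $H$ is a part of the first group.
The first group exists only in the analysis.
Let $Z$ be the messages of the first group, and let $Y$ be the messages of the body.
Two applications of the random access argument~\cite{Nay99} give, on average over the labels,
\[
	I(T_1;Z)\leq 2b\qquad\text{and}\qquad I(T_1;Y\mid Z)\leq b/w.
\]
The first holds because the center is only one of many similar vertices from the viewpoint of a group.
The second holds because the first group is only one of many similar groups from the viewpoint of the center.

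Now consider $k$ independent copies of $Y$, all generated from the same $T_1$.
Together they contain at most $2b+kb/w$ bits of information about $T_1$.
On the other hand, if all possible states of $Y$ were pairwise far apart, then $k=O(b)$ copies would identify $T_1$~\cite{BK02,HW12}.
This is a contradiction when the entropy of $T_1$ is a large constant times $b$.
The argument is similar in spirit to the classical double Markovity lemma~\cite{CK11}: whatever $Y$ knows about $T_1$ is also known to the conditionally independent system $Z$, so it behaves like a short deterministic function of $T_1$.

\subsection{Making the gadgets share their sides}
The lemma gives a gadget with $K=T\cap T'$, $X_0=T\setminus T'$ and $X_1=T'\setminus T$, but it gives no control over where these sets lie.
We need $X_0$ and $X_1$ to fall into two tiny sets common to all gadgets, and $K$ to avoid them.
What we do know is that all three sets are contained in a nearly uniform set $H$.
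Hence their distribution is \emph{spread}, and by a theorem of Frankston, Kahn, Narayanan and Park~\cite{FKNP21}, random sides of size $O(b\log b)$ accommodate some gadget for a constant fraction of the bodies.

\section{Confusable Neighborhoods}\label{sec_conf}
In this section, we fix arbitrary states $\rho_v(N)$ on $b\geq1$ qubits.
They need not come from a correct scheme.

\paragraph{Notation and standard facts.}
Logarithms are in base $2$.
We write $S$ for von Neumann entropy, $I$ for quantum mutual information, $H_2$ for binary entropy, and $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$ for fidelity.
We freely use the chain rule, strong subadditivity, data processing, the multiplicativity of $F$ under tensor products, and the bound $I(X;A)\leq q$ for a classical $X$ and a system $A$ of $q$ qubits (see~\cite{Wil17}).
Systems are \emph{independent given $X$} if their joint state is a tensor product for every value of $X$.
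We also need the following facts.

\begin{itemize}
\item[(F1)] If $X$ is classical and $A_1,\ldots,A_k,B$ are independent given $X$, then
\[
	I(X;A_1\cdots A_k\mid B)\leq\sum_i I(X;A_i\mid B)\leq\sum_i I(X;A_i).
\]
Indeed, the left side equals $S(A_1\cdots A_k\mid B)-\sum_iS(A_i\mid X)$, and we have $S(A_1\cdots A_k\mid B)\leq\sum_iS(A_i\mid B)\leq\sum_iS(A_i)$.

\item[(F2)] Let $X=(X_1,\ldots,X_k)$ be classical, let $Z=(Z_1,\ldots,Z_k)$, and suppose that the $k$ pairs $(X_i,Z_i)$ are in a tensor product state.
Then for any further system $A$,
\[
	\sum_i I(X_i;AZ_{-i}\mid Z_i)\leq I(X;A\mid Z),
\]
where $Z_{-i}$ is $Z$ without $Z_i$.
Indeed, $I(X_i;Z_{-i}\mid Z_i)=0$ and $I(X_i;X_{<i}\mid Z)=0$, so the $i$-th term equals $I(X_i;A\mid Z)\leq I(X_i;A\mid ZX_{<i})$, and the chain rule applies.
With trivial $Z$, this says $\sum_iI(X_i;A)\leq I(X;A)$ for independent $X_1,\ldots,X_k$.

\item[(F3)] If $X$ is a uniform bit, and the two corresponding states of $A$ have fidelity at least $1-\eta$, then $I(X;A)\leq H_2(\eta/2)$.
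Indeed, by Uhlmann's theorem, the two states have purifications whose overlap is their fidelity $f$.
The average of the purifications has eigenvalues $(1\pm f)/2$, and discarding the purifying system cannot increase the information.

\item[(F4)] (Barnum and Knill~\cite{BK02}.)
If a state is drawn from $\sigma_1,\ldots,\sigma_D$ with probabilities $p_1,\ldots,p_D$, then some measurement identifies its index with error probability at most $\sum_{i\neq j}\sqrt{p_ip_j}\,F(\sigma_i,\sigma_j)$.
\end{itemize}

\paragraph{Groups.}
Let $h=64b$ and $w=3200b$.
For a set $H$ of $h$ labels, let $\cT(H)$ be the family of its subsets of size $h/2$.
A \emph{group} is a pair $(H,R)$ of disjoint label sets with $|H|=h$ and $|R|=h-1$.
We call the vertices in $H$ \emph{hubs}, and those in $R$ \emph{decoys}.
Given a vertex $v\notin H\cup R$ and a set $T\in\cT(H)$, we \emph{attach the group to $v$ through $T$} by adding the following edges:
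\begin{enumerate}
	\item a path through all hubs, in increasing order of their labels;
	\item for every decoy $r$, the edges from $r$ to an independent uniformly random set $T_r\in\cT(H)$;
	\item the edges from $v$ to $T$.
\end{enumerate}
The vertices of the group have no other edges, and the resulting graph on $H\cup R\cup\{v\}$ is always connected.
Let $Z_{v,H,R}(T)$ be the joint state of the messages of $H\cup R$, averaged over the sets $T_r$.

\paragraph{Bodies.}
A \emph{body} is a tuple
\[
	\beta=\bigl(v,u,(H_2,R_2),\ldots,(H_w,R_w)\bigr)
\]
consisting of a \emph{center} $v$, a \emph{port} $u$ and $w-1$ groups, with all labels distinct.
It has $s=2+(w-1)(2h-1)$ labels.
Note that $h^2\leq s=O(b^2)$.
To \emph{instantiate} the body, we add the edge $\{v,u\}$, and attach each group $(H_i,R_i)$ to $v$ through an independent uniformly random set $T_i\in\cT(H_i)$.

Write $Z_i=Z_{v,H_i,R_i}$.
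For a set $T$ of labels outside the body, define
\begin{equation}\label{eq_Y}
	Y_\beta(T)=\E_{T_2,\ldots,T_w}\Bigl[\rho_v\bigl(\{u\}\cup T\cup T_2\cup\cdots\cup T_w\bigr)\otimes Z_2(T_2)\otimes\cdots\otimes Z_w(T_w)\Bigr].
\end{equation}
This is the state of the messages of all vertices in the body other than the port, when the neighbors of the center outside the body are exactly $T$.

\begin{definition}
A set $H$ of $h$ labels outside $\beta$ is \emph{confusable for $\beta$} if there are distinct $T,T'\in\cT(H)$ with $F(Y_\beta(T),Y_\beta(T'))\geq0.99$.
\end{definition}

\begin{lemma}\label{lem_conf}
Let $L\subseteq[n]$ have at least $s+2h$ labels.
Choose a body $\beta$ and a disjoint set $H$ of $h$ labels uniformly at random from $L$.
Then $H$ is confusable for $\beta$ with probability at least $1/2$.
\end{lemma}

For the analysis, put $H_1=H$, and complete it to a group by choosing $h-1$ further random labels $R_1$ from $L$.
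For fixed labels, let $T_1$ be uniform in $\cT(H_1)$, and let $Y$ and $Z$ be systems whose joint state given $T_1$ is
\[
	Y_\beta(T_1)\otimes Z_{v,H_1,R_1}(T_1).
\]
The quantities $I(T_1;Z)$ and $I(T_1;Y\mid Z)$ are functions of the labels.
We bound their expectations in the next two lemmas.

\begin{lemma}\label{lem_group}
$\E[I(T_1;Z)]\leq2b$.
\end{lemma}

\begin{lemma}\label{lem_center}
$\E[I(T_1;Y\mid Z)]\leq b/w$.
\end{lemma}

Their proofs are in Section~\ref{sec_info}.
We first derive Lemma~\ref{lem_conf} from them.

\begin{proof}[Proof of Lemma~\ref{lem_conf}]
Let $k=100h$, so that $kb/w=2b$.
By Lemmas~\ref{lem_group} and~\ref{lem_center} and Markov's inequality, with probability at least $1/2$ over the labels,
\begin{equation}\label{eq_good}
	I(T_1;Z)+k\cdot I(T_1;Y\mid Z)\leq8b.
\end{equation}
We show that $H$ is confusable whenever \eqref{eq_good} holds.

Let $Y^{(1)},\ldots,Y^{(k)},Z$ be independent given $T_1$, where each $Y^{(i)}$ is in the state $Y_\beta(T_1)$.
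By the chain rule, (F1) and \eqref{eq_good},
\begin{equation}\label{eq_copies}
	I(T_1;Y^{(1)}\cdots Y^{(k)})\leq I(T_1;Z)+I(T_1;Y^{(1)}\cdots Y^{(k)}\mid Z)\leq8b.
\end{equation}

Suppose that $H$ is not confusable.
Then the states $Y_\beta(T)^{\otimes k}$, for $T\in\cT(H)$, have pairwise fidelity less than $0.99^k\leq e^{-h}$.
Their number $D=\binom{h}{h/2}$ satisfies $2^{h/2}\leq D\leq2^h$.
By (F4), some measurement of the $k$ copies recovers $T_1$ with error probability at most $De^{-h}\leq(2/e)^h\leq1/2$.
Fano's inequality and data processing then give
\[
	I(T_1;Y^{(1)}\cdots Y^{(k)})\geq\tfrac12\log D-1\geq\frac h4-1=16b-1>8b,
\]
contradicting \eqref{eq_copies}.
\end{proof}

\subsection{The two information bounds}\label{sec_info}

\begin{proof}[Proof of Lemma~\ref{lem_group}]
The quantity $I(T_1;Z)$ depends only on $(v,H_1,R_1)$.
Condition on $H_1$ and on the set $R^+=R_1\cup\{v\}$.
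Then $v$ is a uniformly random element of $R^+$.

Consider the graph on $H_1\cup R^+$ that consists of the path through $H_1$ and, for every $r\in R^+$, the edges from $r$ to an independent uniformly random set $U_r\in\cT(H_1)$.
Let $M$ be the messages of all $2h$ vertices in this graph.
For every $r\in R^+$, if we condition on $U_r$ and discard the message of $r$, then the rest of $M$ is in the state $Z_{r,H_1,R^+\setminus\{r\}}(U_r)$.
Hence, when $v=r$, we have $I(T_1;Z)\leq I(U_r;M)$ by data processing.
By (F2),
\[
	\sum_{r\in R^+}I(U_r;M)\leq I\bigl((U_r)_{r\in R^+};M\bigr)\leq2hb.
\]
Dividing by $|R^+|=h$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_center}]
Fix all labels.
Let $T_i\in\cT(H_i)$ be independent and uniform for $i=1,\ldots,w$.
Given these sets, let $M,Z_1,\ldots,Z_w$ be independent systems, where $M$ is in the state $\rho_v(\{u\}\cup T_1\cup\cdots\cup T_w)$ and $Z_i$ is in the state $Z_{v,H_i,R_i}(T_i)$.
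The pairs $(T_i,Z_i)$ are in a tensor product state.
By (F2) and then (F1),
\[
	\sum_{i=1}^wI(T_i;MZ_{-i}\mid Z_i)\leq I(T_1\cdots T_w;M\mid Z_1\cdots Z_w)\leq I(T_1\cdots T_w;M)\leq b.
\]
The state of $M$ depends only on the union of the sets $T_i$, so permuting the $w$ groups permutes the terms on the left.
The joint distribution of the labels is invariant under such permutations.
Thus, all $w$ terms have the same expectation, and it is at most $b/w$.

Finally, by \eqref{eq_Y}, the state of $(MZ_{-1},Z_1)$ given only $T_1$ is $Y_\beta(T_1)\otimes Z_{v,H_1,R_1}(T_1)$.
So the first term is $I(T_1;Y\mid Z)$.
\end{proof}

\section{Quantum Sketch Size Lower Bound}\label{sec_lb}
We now turn to the main theorem.

\begin{restated}
Every quantum sketching scheme without shared randomness or entanglement that decides \con{} with probability at least $2/3$ on every $n$-node graph has sketch size $\Omega((n/\log n)^{1/4})$.
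\end{restated}

Fix a scheme with sketch size $b$.
By padding the messages, we may assume that $b$ exceeds a sufficiently large absolute constant.

\begin{definition}
A \emph{gadget} is a tuple $(\beta,K,X_0,X_1)$ of a body and three label sets, all four pairwise disjoint, such that $X_0$ and $X_1$ are nonempty and
\[
	F\bigl(Y_\beta(K\cup X_0),Y_\beta(K\cup X_1)\bigr)\geq0.99.
\]
Its \emph{private labels} are those in $\beta$ and $K$.
\end{definition}

\begin{lemma}\label{lem_pack}
There is an integer $n_0(b)=O(b^4\log b)$ such that every set $L\subseteq[n]$ of $n_0(b)$ labels contains disjoint sets $P_0,P_1$ and gadgets $(\beta_j,K_j,X_{j,0},X_{j,1})$, for $j\in[J]$, with the following properties:
\begin{itemize}
	\item[(a)] $X_{j,0}\subseteq P_0$ and $X_{j,1}\subseteq P_1$ for every $j$;
	\item[(b)] the sets of private labels are disjoint from each other and from $P_0\cup P_1$;
	\item[(c)] $J>50b\cdot|P_0\cup P_1|$.
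\end{itemize}
\end{lemma}

We prove the lemma in Section~\ref{sec_pack}.
Suppose that $n>n_0(b)$.
Apply the lemma to any set $L$ of $n_0(b)$ labels, and pick an \emph{anchor} $a\in[n]\setminus L$.
Let $v_j$ and $u_j$ be the center and the port of $\beta_j$, and let $P=P_0\cup P_1$.
Since $J\geq1$, both sides are nonempty.
A label is \emph{unused} if it is not the anchor, not in $P$, and not a private label of any of the $J$ gadgets.

\paragraph{Hard distribution.}
For $z\in\{0,1\}^J$ and $j^*\in[J]$, we generate a random graph $G(z,j^*)$ on $[n]$ as follows.
\begin{enumerate}
	\item Add a path through $P_0$ and a path through $P_1$, in increasing order of labels.
	\item Instantiate all bodies $\beta_j$ independently.
	\item For every $j$, join $v_j$ to all vertices in $K_j\cup X_{j,z_j}$.
	\item Join the anchor to the smallest vertex of $P_0$ and to all unused vertices.
	\item Join the anchor to the port $u_{j^*}$.
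\end{enumerate}
The private vertices of each gadget induce a connected subgraph.
Before the last step, this subgraph is attached to $P_{z_j}$ and to nothing else, so the graph has exactly two components.
One contains $P_0$ and the anchor, and the other contains $P_1$.
The last edge joins them if and only if $z_{j^*}=1$.
Therefore,
\begin{equation}\label{eq_conn}
	G(z,j^*)\text{ is connected}\quad\Longleftrightarrow\quad z_{j^*}=1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We show that the scheme cannot be correct if $n>n_0(b)$.
The messages on $G(z,j^*)$ fall into three classes.
\begin{itemize}
	\item The neighborhoods of the anchor, the ports, the vertices in the sets $K_j$ and the unused vertices are determined by $j^*$.
	Let $\sigma(j^*)$ be the state of their messages.
	\item The neighborhoods of the vertices in $P$ are determined by $z$.
	Let $A(z)$ be the state of their messages, which has $b|P|$ qubits.
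	\item The messages of the remaining vertices of $\beta_j$, averaged over its instantiation, are in the state $B_j(z_j)=Y_{\beta_j}(K_j\cup X_{j,z_j})$.
\end{itemize}
The bodies are instantiated independently.
Hence, averaged over the instantiations, the referee receives
\[
	\sigma(j^*)\otimes A(z)\otimes B_1(z_1)\otimes\cdots\otimes B_J(z_J).
\]

Let $z$ be uniformly random, and write $B=B_1\cdots B_J$.
For any fixed $j^*$, we can append $\sigma(j^*)$ to $AB$ and run the referee.
If the scheme is correct, then by \eqref{eq_conn} this measurement outputs $z_{j^*}$ with probability at least $2/3$.
By Fano's inequality,
\[
	I(z_{j^*};AB)\geq1-H_2(1/3)>0.08.
\]
The state of $AB$ does not depend on $j^*$, so summing over $j^*$ and using (F2) gives $I(z;AB)>0.08J$.

On the other hand, $A,B_1,\ldots,B_J$ are independent given $z$.
By (F1), (F3) and property (c),
\[
	I(z;AB)\leq I(z;A)+\sum_{j=1}^JI(z_j;B_j)\leq b|P|+J\cdot H_2(0.005)<(0.02+0.046)J.
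\]
This is a contradiction.
Thus $n\leq n_0(b)=O(b^4\log b)$, which implies $b=\Omega((n/\log n)^{1/4})$.
\end{proof}

\subsection{Many gadgets with common sides}\label{sec_pack}
It remains to prove Lemma~\ref{lem_pack}.
A random subset $Q$ of a finite set $\Omega$ is \emph{$\kappa$-spread} if $\Pr[C\subseteq Q]\leq\kappa^{-|C|}$ for every $C\subseteq\Omega$.
We use the following form of the theorem of~\cite{FKNP21}, which builds on~\cite{ALWZ21}.

\begin{theorem}[{\cite[Theorem 1.1]{FKNP21}}]\label{thm_spread}
There is an absolute constant $C_0\geq1$ such that the following holds.
Let $Q\subseteq\Omega$ be $\kappa$-spread, with $2\leq|Q|\leq\ell$ always, and let $p=C_0(\log\ell)/\kappa\leq1$.
If every element of $\Omega$ is selected independently with probability $p$, then with probability at least $1/2$, the selected set contains some set in the support of $Q$.
\end{theorem}

The theorem is stated in~\cite{FKNP21} in terms of the fractional expectation-threshold.
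That threshold is at most $1/\kappa$ for any increasing family that supports a $\kappa$-spread distribution, which gives the form above.

\begin{proof}[Proof of Lemma~\ref{lem_pack}]
Let
\[
	m=\lceil4000\,C_0\,bh\log h\rceil\qquad\text{and}\qquad n_0(b)=2ms.
\]
Then $m\geq h^2$ and $n_0(b)=O(b^4\log b)$.
Choose $m$ pairwise disjoint bodies $\beta_1,\ldots,\beta_m$ uniformly at random from $L$.
Let $W$ be the set of remaining labels in $L$, so $|W|=ms\geq mh^2$.

Next, we color $W$ at random.
There are $m+2$ colors, named $0,1,*_1,\ldots,*_m$.
Let
\[
	p=\frac{4C_0h\log h}{|W|}.
\]
Independently for each label in $W$, we give it at most one color, choosing each color with probability $p$.
This is possible because $(m+2)p\leq12C_0(\log h)/h\leq1$ for large $b$.
Let $P_0$ and $P_1$ be the sets of labels with colors $0$ and $1$.

We say that an index $j\in[m]$ \emph{succeeds} if there is a gadget $(\beta_j,K,X_0,X_1)$ such that $X_0\subseteq P_0$, $X_1\subseteq P_1$, and all labels in $K$ have color $*_j$.
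Taking one such gadget for every successful index gives a collection with properties (a) and (b).
We claim that each $j$ succeeds with probability at least $1/8$.

Fix $j$, and let $q$ be the fraction of the $h$-element subsets of $W$ that are confusable for $\beta_j$.
If $H$ is a uniformly random such subset, confusable or not, then by symmetry $(\beta_j,H)$ has the distribution in Lemma~\ref{lem_conf}.
Hence $\E[q]\geq1/2$, and since $q\leq1$, we have $q\geq1/4$ with probability at least $1/3$.
Fix any choice of the bodies for which $q\geq1/4$.

For each confusable $H\subseteq W$, fix a pair $T,T'\in\cT(H)$ that witnesses it.
Since $T$ and $T'$ are distinct and have the same size, both $T\setminus T'$ and $T'\setminus T$ are nonempty.
Thus $(\beta_j,T\cap T',T\setminus T',T'\setminus T)$ is a gadget.
We encode it as a subset of $\Omega=W\times\{0,1,*_j\}$:
\[
	Q(H)=\bigl((T\setminus T')\times\{0\}\bigr)\cup\bigl((T'\setminus T)\times\{1\}\bigr)\cup\bigl((T\cap T')\times\{*_j\}\bigr).
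\]
We have $2\leq|Q(H)|\leq h$.
Let $H$ be uniformly random among the confusable sets.
A set $C\subseteq\Omega$ of size $c\geq1$ can be contained in $Q(H)$ only if it involves $c$ distinct labels and all of them lie in $H$.
Therefore,
\[
	\Pr[C\subseteq Q(H)]\leq\frac1q\left(\frac h{|W|}\right)^c\leq\left(\frac{4h}{|W|}\right)^c.
\]
So $Q(H)$ is $\kappa$-spread for $\kappa=|W|/(4h)$, and $p=C_0(\log h)/\kappa$.

Let $\Gamma\subseteq\Omega$ be the set of pairs $(x,\gamma)$ such that $x$ has color $\gamma$.
The index $j$ succeeds whenever $\Gamma$ contains some $Q(H)$.
Let $\Gamma'$ contain every element of $\Omega$ independently with probability $p$.
By Theorem~\ref{thm_spread}, $\Gamma'$ contains some $Q(H)$ with probability at least $1/2$.
Both $\Gamma$ and $\Gamma'$ are independent across labels.
On the three pairs with a given label, their total variation distance is $3(p-p(1-p)^2)\leq6p^2$.
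Hence, the total variation distance between $\Gamma$ and $\Gamma'$ is at most
\[
	6p^2|W|=\frac{96\,C_0^2h^2\log^2h}{|W|}\leq\frac{96\,C_0^2\log^2h}{h^2}\leq\frac18
\]
for large $b$.
It follows that $j$ succeeds with probability at least $\frac13\cdot(\frac12-\frac18)=\frac18$, as claimed.

Finally, let $J$ be the number of successful indices.
We have $\E[|P_0\cup P_1|]=2p|W|=8C_0h\log h$, so
\[
	\E\bigl[J-50b\cdot|P_0\cup P_1|\bigr]\geq\frac m8-400\,C_0\,bh\log h>0.
\]
Some outcome therefore satisfies (c) as well.
\end{proof}

\subsection{Extending to other resources}\label{sec_ext}

\paragraph{Average sketch size.}
Suppose that player $v$ sends $b_v$ qubits, where $b_v$ may depend on $v$.
The proof never uses the sketch size of a player outside $L$.
Thus, in a correct scheme, for every sufficiently large $b$, at most $n_0(b)$ players have $b_v\leq b$.
Otherwise, we could choose $L$ among them and still have a label left for the anchor.
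Taking the largest $b$ with $n_0(b)\leq n/2$ shows that the average of the $b_v$ is $\Omega((n/\log n)^{1/4})$.

\paragraph{Entanglement with the referee.}
Suppose that each player shares an arbitrary input-independent state with the referee, and that these $n$ states are in tensor product.
Let $\rho_v(N)$ now denote the joint state of the message $M_v$ and the referee's share $E_v$.
Since $E_v$ does not depend on the input, every classical $X$ that determines the neighborhood of $v$ satisfies
\[
	I(X;M_vE_v)=I(X;M_v\mid E_v)\leq2b.
\]
By (F1), any $k$ players together reveal at most $2bk$ bits of information about their neighborhoods.
This is the only way in which the proof uses the sketch size, so it goes through with $2b$ in place of $b$.

\paragraph{Limited shared randomness.}
Theorem~\ref{thm_main} also determines, up to a constant factor, how much shared randomness short sketches need.

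\begin{corollary}
If the players and the referee share $r$ random bits, then any quantum scheme for \con{} with error probability at most $1/3$ has sketch size $\Omega(2^{-r}(n/\log n)^{1/4})$.
Consequently, $\Theta(\log n)$ shared random bits are necessary and sufficient for polylogarithmic sketch size.
\end{corollary}

\begin{proof}
Given such a scheme with sketch size $b$, let each player send its message for all $2^r$ values of the shared string.
The referee picks a value uniformly at random, and keeps only the corresponding messages.
The new scheme uses no shared randomness, has the same error probability, and has sketch size $2^rb$.
Theorem~\ref{thm_main} gives the bound.
In particular, polylogarithmic $b$ requires $r\geq(1/4-o(1))\log n$.

For the upper bound, there are fewer than $2^{n^2}$ graphs on $[n]$.
By Newman's argument~\cite{New91}, the random string in the scheme of~\cite{AGM12} can therefore be drawn from a fixed list of $O(n^2)$ strings, while keeping the error below $1/3$ on every graph.
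\end{proof}

\end{document}
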